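\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{geometry,amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{MainThm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\symp}{\mathfrak{sp}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\vac}{\mathbf{1}}
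\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sl}{Sl}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sdim}{sdim}

\title[{}]{Inverse Hamiltonian reduction and level--rank duality for $\W$-superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the completion of a vertex superalgebra at a point of its associated variety is the tensor product of free fields with a canonical transversal slice. The slice of $\W^k(\g,f)$ at a nilpotent point $y$ is the completion of $\W^k(\g,y)$. This is an inverse Hamiltonian reduction, in completed form, for all basic Lie superalgebras, all levels and all comparable nilpotent orbits. It follows that one isomorphism between simple $\W$-superalgebras produces another at each nilpotent point of the associated variety. We deduce a level--rank duality for arbitrary nilpotent elements of the associated variety at the boundary admissible levels of $\sll_{m|n}$ and $\osp_{m|n}$. For $\sll_N$, this proves the isomorphisms predicted by Argyres--Douglas theories. In the orthosymplectic case, it exchanges orthogonal and symplectic $\W$-algebras.
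\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a basic simple Lie superalgebra, possibly a Lie algebra. Each even nilpotent element $f$ and each level $k\in\C$ give a $\W$-superalgebra $\W^k(\g,f)$ \cite{KRW}, with simple graded quotient $\W_k(\g,f)$. Much of what is known about these algebras comes from two kinds of relations among them.

\emph{Dualities} change $\g$. The Feigin--Frenkel duality \cite{FF}, the Feigin--Semikhatov duality \cite{CGN} and the Gaiotto--Rap\v c\'ak trialities \cite{CL1,CL2} are the main examples. Their proofs use screening operators or universal $\W_\infty$-algebras, and require $f$ to be principal or of hook type.

\emph{Inverse Hamiltonian reductions} change $f$. They embed $\W^k(\g,f)$ into the tensor product of free fields with $\W^k(\g,y)$, for a larger nilpotent element $y$. They were found case by case \cite{Sem,Ada,AKR,Fe,FN}, and then by Butson and Nair for all nilpotent orbits of type $A$ at generic level \cite{BN}. In the opposite direction, Genra and Juillard obtain $\W^k(\g,y)$ from $\W^k(\g,f)$ under compatibility conditions on the pair \cite{GJ}.

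Fasquel and Nakatsuka \cite{FN} linked the two kinds of relations for the subregular $\W$-algebra of type $B$, and proposed inverse reduction as the way to understand further dualities. Physics predicts dualities far beyond hook type. The simple $\W$-algebras at the boundary admissible levels $k=-h^\vee+h^\vee/q$ are attached to Argyres--Douglas theories \cite{XY}. Coincidences among these theories suggest that, for $\sll_N$, the algebra is unchanged when a Jordan block of size $q$ is removed from $f$, and also when every block size $\lambda_i$ is replaced by $q-\lambda_i$ \cite{XY,BMSSS}. To our knowledge, this has been proved when both sides are principal \cite{Lin} and at collapsing levels, where one side is affine \cite{AvEM,AMP}. For rational boundary $\W$-algebras of type $A$, equalities of characters and of modular data were obtained by Arakawa, Blatt, van Ekeren and Yan \cite{ABvEY}.

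In this paper we construct inverse Hamiltonian reduction in general, after completion. We then use it to prove these dualities, together with their orthosymplectic and super analogues.

\subsection{Results}

To a point $x$ of the associated variety $X_V$ of a vertex superalgebra $V$ we attach a completion $\widehat V_x$. We prove that it factors into free fields and a \emph{slice} $\Sl(\widehat V_x)$, which is unique up to isomorphism (Theorem~\ref{splitting}). The associated variety of $\W^k(\g,f)$ is the even part of the Slodowy slice $S_f$. It meets every nilpotent orbit whose closure contains $f$.

\begin{MainThm}[Theorem \ref{iHR}]\label{main1}
For every $k\in\C$ and every even nilpotent $y\in S_f$, we have
$$\W^k(\g,f)\hookrightarrow \widehat{\W^k(\g,f)}_y\simeq \widehat{\W^k(\g,y)}\ho\widehat\F.$$
Here $\F$ is a product of $\beta\gamma$-systems and free fermions with $\dim\g^f-\dim\g^y$ generators, and the two factors on the right are completed with respect to the conformal weight.
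\end{MainThm}

This is a chiral analogue of Weinstein's splitting theorem \cite{Wei} and of Losev's decomposition theorem for finite $\W$-algebras \cite{Los}, which served as our models. Localization of $\W$-algebras along their associated varieties goes back to \cite{AKM}, and deformation theory is also the tool of \cite{BN}.

The slice depends only on the vertex superalgebra and the point. It does not depend on a presentation as a BRST reduction. This has the following consequence.

\begin{MainThm}[Theorem \ref{propagation}]\label{main2}
Suppose that $\W_k(\g,f)\simeq\W_{k'}(\g',f')$. Let $y\in S_f$ and $y'\in S_{f'}$ be corresponding points of the associated varieties. If they are nilpotent, then
$$\W_k(\g,y)\simeq\W_{k'}(\g',y').$$
\end{MainThm}

We apply it to the following three families of levels. Here $q\geq2$, $t=m-n$, and the fraction in the last column is required to be in lowest terms.
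\begin{equation}\label{families}
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccccc}
&\g&(a,b)&h^\vee&q&\kappa=k+h^\vee\\\hline
\mathrm{(A)}&\sll_{m|n}&\str(ab)&t&\text{any}&t/q\\
\mathrm{(O1)}&\osp_{m|n}&\half\str(ab)&t-2&\text{odd}&(t-2)/q\\
\mathrm{(O2)}&\osp_{m|n}&\half\str(ab)&t-2&\text{even}&t/q
\end{array}
\end{equation}
We allow $m=0$ or $n=0$, so that (A) and (O1) contain the boundary admissible levels of $\sll_N$, $\so_N$ and $\symp_N$. Let $f$ have Jordan types $\lambda$ and $\mu$ on the even and odd parts of $\C^{m|n}$. We write $\W_q(\lambda|\mu)$ for $\W_k(\g,f)$ in a given family, and $q-\lambda$ for the partition formed by the nonzero numbers $q-\lambda_i$.

\begin{MainThm}[Theorem \ref{duality}]\label{main3}
Assume that all parts of $\lambda$ and $\mu$ are at most $q$.
\begin{enumerate}[font=\normalfont]
\item Adding or removing parts equal to $q$ does not change $\W_q(\lambda|\mu)$.
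\item There are isomorphisms of conformal vertex superalgebras
$$\W_q(\lambda|\mu)\simeq\begin{cases}\W_q(q-\lambda\,|\,q-\mu)&\text{in the families {\rm (A)} and {\rm (O2)}},\\ \W_q(q-\mu\,|\,q-\lambda)&\text{in the family {\rm (O1)}}.\end{cases}$$
\end{enumerate}
\end{MainThm}

For Lie algebras, the assumption says exactly that $f$ lies in the associated variety of $L_k(\g)$ \cite{Ara}. The family (A) with $\mu=\emptyset$ gives the isomorphisms predicted above. The family (O1) identifies each such boundary $\W$-algebra of orthogonal type with one of symplectic type, and conversely. It also follows that every exceptional boundary $\W$-algebra of a classical Lie algebra is a principal $\W$-algebra (Corollary~\ref{rational}).

\subsection{Outlook}

Main Theorem~\ref{main1} concerns completions. It does not replace the algebraic embeddings cited above as a source of weight modules. One should not expect a Zariski-local factorization in all types, since its finite analogue is close to the Gelfand--Kirillov conjecture, which fails in most types \cite{Pre}. It would be interesting to know for which pairs $(f,y)$ the completion can be avoided.

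Main Theorem~\ref{main2} applies to every collapsing level, including those of exceptional type found in \cite{AvEM}. We have not listed the resulting isomorphisms. Formula \eqref{odd function} below suggests a uniform answer: a boundary $\W$-algebra should depend only on the image of $\g$, viewed as a Lie algebra with an $\sll_2$-action, in a Verlinde-type quotient at level $q-2$.

\subsection{Plan of the paper}
Sect.~\ref{sec:slices} constructs slices of vertex superalgebras. In Sect.~\ref{sec:iHR} we compute them for $\W$-superalgebras and prove Main Theorems~\ref{main1} and \ref{main2}. Sect.~\ref{sec:levels} studies the levels \eqref{families} and establishes two collapsing isomorphisms. In Sect.~\ref{sec:duality} we deduce the level--rank duality and discuss the rational case.

\section{Slices of vertex superalgebras}\label{sec:slices}

\subsection{Completion at a point}
Let $V$ be a vertex superalgebra such that the Poisson superalgebra $R_V=V/V_{(-2)}V$ is finitely generated. The associated variety $X_V$ is the set of algebra homomorphisms $R_V\to\C$. We view $x\in X_V$ as a functional on $V$, with kernel $\fm$. Let $I^n\subset V$ be the span of the monomials
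\begin{equation}\label{monomials}
b^1_{(-n_1-1)}\cdots b^r_{(-n_r-1)}\vac,\qquad b^i\in\fm,\quad n_i\geq0,
\end{equation}
of \emph{degree} $\sum_i(2n_i+1)\geq n$. Thus $I^n=V$ for $n\leq0$, $I^1=\fm$, and $I^1/I^2$ is the cotangent superspace of $\operatorname{Spec}R_V$ at $x$.

\begin{lemma}\label{estimate}
For all $m,n,j\in\Z$, we have
\begin{equation}\label{filtration}
I^m{}_{(j)}I^n\subset I^{m+n-2j-2}.
\end{equation}
\end{lemma}

\begin{proof}
We first show that $a_{(j)}I^n\subset I^{n-2j-1}$ for $a\in\fm$. For $j<0$ this is the definition. For $j\geq0$, we use induction on the length of a monomial $b_{(-p-1)}v$ with $v\in I^{n-2p-1}$. We have
$$a_{(j)}b_{(-p-1)}v=\pm b_{(-p-1)}a_{(j)}v+\sum_{i\geq0}\tbinom ji(a_{(i)}b)_{(j-p-1-i)}v.$$
Write $a_{(i)}b$ as the sum of an element of $\fm$ and a multiple of $\vac$. The latter contributes only if $j=p+i$, and then $v\in I^{n-2j-1}$. All other terms lie in $I^{n-2j-1}$ by induction. The general case follows by induction on the length of the left factor, from
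\[(b_{(-p-1)}c)_{(j)}=\sum_{i\geq0}\tbinom{p+i}{i}\left(b_{(-p-1-i)}c_{(j+i)}\pm c_{(j-p-1-i)}b_{(i)}\right).\qedhere\]
\end{proof}

Hence all products extend to $\widehat V_x=\varprojlim V/I^n$. We record the structure so obtained.

\begin{definition}
A \emph{formal vertex superalgebra} is a superspace $A$ with a complete filtration $A=I^0\supset I^1\supset\cdots$, a vacuum vector, and products which satisfy \eqref{filtration}, the vacuum axioms and the Borcherds identity. We require that $\dim I^0/I^1=1$, that $T^*A:=I^1/I^2$ is finite-dimensional, and that $T^*A$ strongly generates $\gr A$.
\end{definition}

Here $I^n=A$ for $n<0$. The sums in the Borcherds identity converge, because $A_{(-j)}A\subset I^{2j-2}$. The graded space $\gr A$ is an ordinary vertex superalgebra, in which $\gr^nA$ has weight $n/2$. The product $a_{(0)}b=\langle a,b\rangle\vac$ defines an even skew-supersymmetric form on $T^*A$. For $A=\widehat V_x$, it is the Poisson bracket evaluated at $x$. Morphisms preserve the filtrations, and a \emph{surjection} is a morphism which maps each $I^n$ onto $I^n$. A surjection $V\to V'$ induces a surjection of the completions at every point of $X_{V'}$.

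We call $V$ \emph{conical} if it is $\half\Z_{\geq0}$-graded with $V_0=\C\vac$. The projection to $V_0$ is then a point of $X_V$, and the completion at this point is $\widehat V=\prod_\Delta V_\Delta$. Indeed, $I^n$ is graded, has finite codimension, and lies in weights $\geq n/2$.

Let $U$ be a finite-dimensional superspace with a nondegenerate even skew-supersymmetric form. The free field algebra $\F(U)$ is generated by $U$, with $a_{(j)}b=\delta_{j,0}\langle a,b\rangle\vac$ for $j\geq0$. It is conical when $U$ is given weight $\half$.

\subsection{Splitting off free fields}
Let $U\subset T^*A$ be a subsuperspace on which the form is nondegenerate. A \emph{free lift} of $U$ is an even section $s\colon U\to I^1$ such that $s(a)_{(j)}s(b)=\delta_{j,0}\langle a,b\rangle\vac$ for $j\geq0$. Its \emph{commutant} is the closed subalgebra
$$B=\{v\in A\mid s(a)_{(j)}v=0\text{ for all }a\in U,\ j\geq0\}.$$

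\begin{theorem}\label{splitting}
Let $A$ be a formal vertex superalgebra and let $U\subset T^*A$ be nondegenerate.
\begin{enumerate}[font=\normalfont]
\item Free lifts of $U$ exist, and any two are conjugate under an automorphism of $A$.
\item The commutant $B$ is a formal vertex superalgebra with $T^*B=U^\perp$, and $A\simeq\widehat{\F(U)}\ho B$. Every closed ideal $\mathfrak i\subset A$ equals $\widehat{\F(U)}\ho(\mathfrak i\cap B)$.
\item If $U$ is a complement to the radical of $T^*A$, then $B$ is independent of $U$ and of its lift, up to isomorphism.
\end{enumerate}
\end{theorem}

In the situation of (3), we call $B$ the \emph{slice} of $A$ and denote it by $\Sl(A)$.

\begin{proof}
Put $G=\gr A$. The subspace $U$ generates a copy of $\F(U)$, and $G=\F(U)\otimes G'$ with $G'$ strongly generated by $U^\perp$, as in \cite{GoS}.

We use the complexes of \cite{BKV}. Let $\widetilde\Omega^p$ be the space of linear maps $U^{\otimes p}\to G[\lambda_1,\dots,\lambda_p]$ which are skew-supersymmetric under simultaneous permutations of the arguments and the variables. The differential is
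$$(\delta\gamma)(a_1,\dots,a_{p+1})=\sum_i\pm\,[a_i{}_{\lambda_i}\gamma(a_1,\dots,\widehat{a_i},\dots,a_{p+1})].$$
The modes $a_{(j)}$, $j\geq0$, act on the polynomial superalgebra $\F(U)$ as the partial derivatives. So $\widetilde\Omega$ is a polynomial de Rham complex tensored with $G'$, and it is exact in positive degrees. The operator $D=\partial+\sum\lambda_i$ commutes with $\delta$ and is injective in positive degrees. Therefore $\Omega=\widetilde\Omega/D\widetilde\Omega$ is also exact in positive degrees. Indeed, if $\delta\gamma=D\eta$, then $\delta\eta=0$, so $\eta=\delta\xi$, and $\gamma-D\xi$ is closed, hence exact.

Eliminating $\lambda_p$ identifies $\Omega^0$ with $G/\partial G$, $\Omega^1$ with $\Hom(U,G)$, and $\Omega^2$ with the skew-supersymmetric $\lambda$-brackets $U\otimes U\to G[\lambda]$. Up to overall signs, the differential on even elements is
$$(\delta h)(a)=h_{(0)}a,\qquad(\delta\phi)(a,b)=[\phi(a)_\lambda b]+[a_\lambda\phi(b)].$$
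The cocycle condition on $\Omega^2$ is the linearized Jacobi identity.

(1) Take any even section $s$, and put $e_j(a,b)=s(a)_{(j)}s(b)-\delta_{j,0}\langle a,b\rangle\vac$. Suppose that $e_j$ takes values in $I^{N-2j}$ for all $j\geq0$. This holds for $N=1$. The symbols $\bar e_j$ in $\gr^{N-2j}A$ vanish for $2j>N$. Skew-symmetry in $A$ and the commutator formula for three elements of $s(U)$ show that $\bar e=\sum_j\lambda^j\bar e_j/j!$ is a cocycle in $\Omega^2$. Write $\bar e=\delta\bar\phi$, with $\bar\phi\colon U\to\gr^{N+1}A$ even, and lift $\bar\phi$ to $\phi\colon U\to I^{N+1}$. Since $\phi(a)_{(j)}\phi(b)\in I^{2N-2j}$, the section $s-\phi$ satisfies our hypothesis with $N+1$ in place of $N$. The iteration converges to a free lift.

Suppose that two free lifts agree modulo $I^{N+1}$, with $N\geq1$. The symbol of their difference is a cocycle in $\Omega^1$. It is thus the symbol of $h_{(0)}$ on $U$, for some even $h\in I^{N+2}$. The derivation $h_{(0)}$ raises the filtration by $N$, and the automorphism $\exp(h_{(0)})$ makes the lifts agree modulo $I^{N+2}$. The product of these automorphisms converges.

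(2) The modes of $s(U)$ satisfy the free field relations. Let $z_i$ run over a homogeneous basis of the creation modes, and let $\partial_i$ be the dual annihilation modes. By \eqref{filtration}, $z_i$ raises the filtration by its degree and $\partial_i$ lowers it by at most the same amount. Hence the operator
$$\Pi=\prod_i\sum_{r\geq0}\frac{(-1)^r}{r!}z_i^r\partial_i^r$$
converges and preserves the filtration. It projects $A$ onto $B$, and it induces the analogous projection of $G$ onto $G'$. So $\gr B=G'$. The modes of $s(U)$ commute with those of $B$. Therefore $z^\alpha\vac\otimes v\mapsto z^\alpha v$ defines a morphism $\widehat{\F(U)}\ho B\to A$, which is bijective on $\gr$. Its inverse is given by Taylor's formula $v=\sum_\alpha\pm z^\alpha\Pi(\partial^\alpha v)/\alpha!$. This formula also gives the statement on ideals.

(3) Another complement is the graph of an even map $\phi$ from $U$ to the radical $P$. There is an even $h\in I^2$, with symbol in $P_{(-1)}U$, such that $h_{(0)}$ acts on $T^*A$ as $\phi$ on $U$ and as zero on $P$. Then $h_{(0)}$ is nilpotent on every $A/I^n$, and $\exp(h_{(0)})$ maps $U$ to the other complement. Now apply (1).
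\end{proof}

If $\C^\times$ acts on $A$, algebraically on each $A/I^n$, and preserves $U$, then every choice in the proof of (1) can be made equivariantly. So there is an equivariant free lift.

\begin{corollary}\label{functoriality}
We have $\Sl(A\ho\widehat{\F(U)})\simeq\Sl(A)$. A surjection $A\to A'$ induces a surjection $\Sl(A)\to\Sl(A')$.
\end{corollary}

\begin{proof}
The first claim follows from Theorem~\ref{splitting} (3). For the second, the form on $T^*A$ is pulled back from $T^*A'$. Hence a complement to the radical and its free lift map to such data for $A'$. The surjection intertwines the two projections $\Pi$.
\end{proof}

\subsection{Recovering a conical algebra}
Let $\mathfrak j(A)$ be the largest ideal of $A$ contained in $I^1$. It is closed. We call $A/\mathfrak j(A)$ the \emph{simple quotient} of $A$. A surjection induces an isomorphism of simple quotients, because its kernel lies in $I^1$. If $V$ is conical, then $\mathfrak j(\widehat V)$ is stable under the grading action. So it is the closure of the maximal proper graded ideal of $V$.

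\begin{proposition}\label{algebraization}
Let $V$ and $V'$ be conical, with $\widehat V\simeq\widehat{V'}$. Then $V\simeq V'$. Suppose moreover that $V$ and $V'$ are simple and graded by conformal vectors, with $L_1V_1=0$ and $L'_1V'_1=0$. Then the isomorphism can be chosen to preserve the conformal vectors.
\end{proposition}

\begin{proof}
Identify both completions with $A$, and let $H$ and $H'$ be the grading operators. Consider the pairs $(g,c)$, with $c\in\C^\times$ and $g$ an even filtered linear automorphism fixing $\vac$, such that
$$g(a_{(j)}b)=c^{-2j-2}(ga)_{(j)}(gb).$$
They form a group, which contains $(c^{2H},c)$ and $(c^{2H'},c)$. Let $D_n$ be the algebraic subgroup of $GL(A/I^n)\times\C^\times$ generated by these two one-parameter subgroups. The limit $\varprojlim D_n$ consists of pairs as above. For $n\geq2$, the maps $D_{n+1}\to D_n$ are onto. Their kernels are unipotent, since $T^*A$ generates $\gr A$.

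Choose a maximal torus of $D_2$ containing the first subgroup, and lift it compatibly to maximal tori of all the $D_n$ containing that subgroup. Do the same for the second subgroup. The two systems of tori are conjugate: they are so in $D_2$, and at each later stage the conjugating element can be corrected by an element of the unipotent kernel. Multiplying it by a suitable $(c^{2H'},c)$, we may take it to be an automorphism of $A$. Thus we may assume that $H$ and $H'$ commute. Their eigenspaces are finite-dimensional, so they have the same finite vectors. This means $V=V'$.

Now let $\omega$ and $\omega'$ be the conformal vectors, and let $w$ be the component of $\omega'$ of $H$-weight two. Comparing $H$-degrees gives $w_{(0)}=\partial$ and $w_{(1)}=H'$. For $v=w-\omega$, skew-symmetry gives
$$0=v_{(0)}\omega=\partial(v-\half\partial L_1v).$$
So $v=\partial J$ for an even $J\in V_1$, and $H'=H-J_{(0)}$. In particular, $J_{(0)}$ is semisimple. If $a\in V_1$ and $J_{(0)}a=0$, then $L_1'a=0$, whence $0=w_{(2)}a=-2J_{(1)}a$. As $V$ is simple and $L_1V_1=0$, the invariant form $a_{(1)}b$ is nondegenerate on $V_1$ \cite{KMP}. It is therefore nondegenerate on $V_1\cap\Ker J_{(0)}$, which contains $J$. Hence $J=0$, $H'=H$ and $\omega'=w=\omega$.
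\end{proof}

\section{Inverse Hamiltonian reduction}\label{sec:iHR}

\subsection{$\W$-superalgebras}\label{sec:W}
Let $\g$ be a basic simple Lie superalgebra, identified with its dual by an invariant form. We also allow $\so_4$ and the zero algebra. Complete an even nilpotent $f$ to an $\sll_2$-triple $\{e,2\sh,f\}$, and let $\g=\bigoplus\g_j$ be the eigenspace decomposition of $\ad\sh$. The Slodowy slice is the affine superspace $S_f=f+\g^e$.

Fix a homogeneous basis $\{e_\alpha\}$ of $\g_{>0}$. The BRST complex is $C=V^k(\g)\otimes\F_f$. The free field algebra $\F_f$ is generated by ghosts $\varphi_\alpha$, $\varphi^*_\alpha$ of ghost number $-1$, $1$, and by neutral fields $\Phi_\alpha$ for $e_\alpha\in\g_{1/2}$. We put $\Phi_\alpha=0$ for the other $\alpha$. The differential is $d=Q_{(0)}$, where $Q_{(0)}Q=0$ and
\begin{equation}\label{Q}
Q=\sum_\alpha\pm:\!p_\alpha\varphi_\alpha^*\!:+\,(\text{terms cubic in the ghosts}),\qquad p_\alpha=e_\alpha-(f,e_\alpha)\pm\Phi_\alpha.
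\end{equation}
The signs depend on parities and play no role below. Decompose $\g=\bigoplus_r\C^r\otimes M_r$ under the triple, and set $m_r=\sdim M_r$. We use the following facts from \cite{KRW} and \cite[Theorems 2.1 and 4.1]{KW04}; see also \cite{DK,KMP}.

\begin{enumerate}[label=(W\arabic*)]
\item $\W^k(\g,f)$ is realized as a subalgebra of cocycles of ghost number zero in $C$. It is conical and freely generated by $\g^f\simeq\bigoplus M_r$, where $M_r$ has weight $(r+1)/2$.
\item Let $\ev\colon C\to R_C\to\C[S_f]$ restrict the currents to $S_f$ and send the generators of $\F_f$ to zero. It kills $dC$ and induces an isomorphism $R_{\W^k(\g,f)}\simeq\C[S_f]$, equivariant for the centralizer of the triple.
\item Let $\kappa=k+h^\vee\neq0$. The grading comes from a conformal vector with $L_1\W^k(\g,f)_1=0$. Modulo the subalgebra generated by $M_1$, it is a nonzero multiple of the generator attached to $f$. The maximal ideal is the radical of the invariant bilinear form. The currents in $M_1$ have the level
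\begin{equation}\label{level}
a_{(1)}b=\kappa(a,b)-\half\str_{\g^f}(\ad a\,\ad b),
\end{equation}
and the central charge is
\begin{equation}\label{cc}
c=\sum_rm_r\frac{3r^2-1}{2}-\frac{h^\vee}{\kappa}\sdim\g-12\kappa(\sh,\sh).
\end{equation}
\end{enumerate}
Formula \eqref{cc} is that of \cite{KRW}, summed over each $\sll_2$-multiplet with the help of the identity $24h^\vee(\sh,\sh)=\sum m_r(r^3-r)$.

\subsection{The BRST complex at a point}
Let $y$ be an even point of $S_f$. By (W2), it is a point of $X_C$ and of $X_{\W^k(\g,f)}$. The completion of $C$ at this point is
\begin{equation}\label{Chat}
\widehat C=\widehat{V^k(\g)}_y\ho\widehat{\F_f}.
\end{equation}
Shift the currents by constants, so that all generators of $C$ vanish at $y$. Their OPEs are linear, so the induction in Lemma~\ref{estimate} can be run with these generators alone. Their creation modes span a Lie superalgebra, in which brackets raise the degree. By the PBW theorem, the ordered monomials of degree $\geq n$ form a basis of $I^n$. Thus $C\to\widehat C$ is injective, and $\gr\widehat C$ is freely generated by $T^*\widehat C$.

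\begin{proposition}\label{BRST}
There is a decomposition $\widehat C=\widehat{\F(K)}\ho B$ as in Theorem~\ref{splitting}, such that $\Ker d=B\oplus d\widehat C$. The projection to $B$ induces an isomorphism
$$\psi\colon\widehat{\W^k(\g,f)}_y\xrightarrow{\simeq}B.$$
\end{proposition}

\proof
\emph{Step 1: the linear part.} The elements $p_\alpha$ vanish at $y$. So $Q\in I^2$, with symbol $\bar Q=\sum\pm p_\alpha\varphi_\alpha^*$. Hence $d$ preserves the filtration and induces $d_0=\bar Q_{(0)}$ on $G=\gr\widehat C$. The relation $d_0^2=0$ gives $\langle p_\alpha,p_\beta\rangle=0$.

The radical of $T^*\widehat C$ is $\g^y$. We have $\g^y\cap\g_{>0}=0$, because $y\in f+\g_{\geq0}$ and $\ad f$ is injective on $\g_{>0}$. So the $p_\alpha$ are linearly independent modulo the radical. Choose homogeneous elements $p^*_\alpha\in T^*\widehat C$ of ghost number zero with $\langle p_\alpha,p^*_\beta\rangle=\delta_{\alpha,\beta}$, and set
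$$K=\operatorname{span}\{\varphi_\alpha,\ p_\alpha,\ p^*_\alpha,\ \varphi_\alpha^*\}.$$
This subspace is nondegenerate and $\bar Q\in\F(K)$. The differential sends $\varphi_\alpha\mapsto\pm p_\alpha$ and $p^*_\alpha\mapsto\pm\varphi_\alpha^*$, so $\F(K)$ is a Koszul complex with cohomology $\C\vac$. We have $G=\F(K)\otimes G'$, where $G'$ is freely generated by $K^\perp$ and has ghost number zero. Therefore
\begin{equation}\label{vanishing}
H^i(G,d_0)=0\quad(i\neq0).
\end{equation}

\emph{Step 2: a normal form for $d$.} Choose a free lift of $K$ which preserves the ghost number. Let $Q_0\in\widehat C$ be the image of $\bar Q\in\F(K)$, so that $Q_{0\,(0)}Q_0=0$. We claim that $d$ is conjugate to $Q_{0\,(0)}$ by an automorphism acting trivially on $G$.

Suppose that $d=(Q_0+R)_{(0)}$, where $R\in I^N$ is odd of ghost number one, $N\geq3$, and $(Q_0+R)_{(0)}(Q_0+R)\in\partial\widehat C$. This holds initially with $N=3$. By skew-symmetry,
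$$2\,Q_{0\,(0)}R+R_{(0)}R\in\partial\widehat C.$$
The second term lies in $I^{2N-2}\subset I^{N+1}$. Since $\partial$ is injective on $G$ in nonzero ghost number, the symbol of $R$ satisfies $d_0\bar R=\partial\eta$, with $d_0\eta=0$. Applying \eqref{vanishing} twice gives $\eta=d_0\bar\xi$ and $\bar R=\partial\bar\xi+d_0\bar h$. Lift $\bar\xi$ and $\bar h$ to $\xi\in I^{N-2}$ and $h\in I^N$, keeping the parities and ghost numbers. Now apply $\exp(h_{(0)})$ to $Q_0+R$. We have $h_{(0)}Q_0\equiv-Q_{0\,(0)}h$ modulo total derivatives, and total derivatives do not affect the zero mode. We obtain the same situation with $N+1$ in place of $N$. The automorphisms converge, which proves the claim.

After changing the free lift, we may thus assume that $d=Q_{0\,(0)}$. Then $d$ acts on $\widehat C=\widehat{\F(K)}\ho B$ through the Koszul differential of the first factor. Hence $\Ker d=B\oplus d\widehat C$, and the projection to $B$ preserves the filtrations and the products.

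\emph{Step 3: comparison with the $\W$-superalgebra.} By (W1) we obtain a morphism $\psi$. On cotangent spaces, it is the natural map
$$T_y^*S_f\to H^0(T^*\widehat C,d_0)=K^\perp.$$
By (W2), $\ev$ induces a left inverse of this map. Moreover,
$$\dim K^\perp=\dim\g+\dim\g_{1/2}-2\dim\g_{>0}=\dim\g^f.$$
So the map is bijective. The source of $\gr\psi$ is spanned by ordered monomials in $T^*_yS_f$, and their images form a basis of $\gr B=G'$. Therefore $\psi$ is an isomorphism.
\endproof

\begin{theorem}\label{iHR}
Let $k\in\C$, and let $y\in S_f$ be even and nilpotent. The slice of $\widehat{\W^k(\g,f)}_y$ is $\widehat{\W^k(\g,y)}$. In particular,
$$\W^k(\g,f)\hookrightarrow\widehat{\W^k(\g,f)}_y\simeq\widehat{\W^k(\g,y)}\ho\widehat{\F(U)},\qquad\dim U=\dim\g^f-\dim\g^y.$$
\end{theorem}

\begin{proof}
By \eqref{Chat}, Proposition~\ref{BRST} and Corollary~\ref{functoriality}, we have
$$\Sl\big(\widehat{\W^k(\g,f)}_y\big)\simeq\Sl(\widehat C)\simeq\Sl\big(\widehat{V^k(\g)}_y\big).$$
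The right-hand side does not involve $f$, so we may replace $f$ by $y$. The origin of the conical algebra $\W^k(\g,y)$ is the point $y\in S_y$. All generators have weight $\geq1$, so the Poisson bracket vanishes there. Hence $\widehat{\W^k(\g,y)}$ is its own slice. The decomposition now follows from Theorem~\ref{splitting}. The first map is injective because $C\to\widehat C$ is.
\end{proof}

Together with Proposition~\ref{algebraization}, this also gives a partial reduction: $\W^k(\g,y)$ is determined by the vertex superalgebra $\W^k(\g,f)$ and the point $y$ of its associated variety.

\subsection{Propagation of isomorphisms}

\begin{theorem}\label{propagation}
Let $V\simeq\W_k(\g,f)\simeq\W_{k'}(\g',f')$. Let $x\in X_V$ be a point whose images $y\in S_f$ and $y'\in S_{f'}$ are nilpotent. Then $\W_k(\g,y)\simeq\W_{k'}(\g',y')$. At noncritical levels, the isomorphism can be chosen to preserve the conformal vectors.
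\end{theorem}

\begin{proof}
Theorem~\ref{iHR} and Corollary~\ref{functoriality} give surjections
$$\widehat{\W^k(\g,y)}\twoheadrightarrow\Sl(\widehat V_x)\twoheadleftarrow\widehat{\W^{k'}(\g',y')}.$$
So the three algebras have the same simple quotient. This quotient is the completion of $\W_k(\g,y)$, and also that of $\W_{k'}(\g',y')$. We conclude by Proposition~\ref{algebraization} and (W3).
\end{proof}

To locate the point $y$ in applications, we need the following inclusion. For Lie algebras it follows from \cite{Ara}.

\begin{lemma}\label{inclusion}
If $f\in X_{L_k(\g)}$, then $X_{\W_k(\g,f)}\subset X_{L_k(\g)}$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{BRST} at the point $f$. Let $N$ be the kernel of $V^k(\g)\to L_k(\g)$, and let $\mathfrak i\subset\widehat C$ be the closure of $N\otimes\F_f$. By assumption $\mathfrak i\subset I^1$. So Theorem~\ref{splitting} (2) gives $\mathfrak i\subset\widehat{\F(K)}\ho\mathfrak j(B)$.

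Let $y\in X_{\W_k(\g,f)}$. The grading gives a polynomial curve $y(s)$ in this variety, with $y(0)=f$ and $y(1)=y$. Evaluation along the curve extends to a continuous map $\widehat C\to\C[\![s]\!]$. This map kills $d\widehat C$ and the maximal graded ideal of $\W^k(\g,f)$. Hence it kills $\mathfrak j(B)$. It is multiplicative for the $(-1)$-product and kills the lower products, so it kills $\mathfrak i$. Thus $N$ vanishes along the curve, and in particular at $y$.
\end{proof}

\section{Some special levels}\label{sec:levels}

Fix $q\geq2$ and one of the families \eqref{families}. Let $E=\C^{m|n}$, with its supersymmetric form in the orthosymplectic case. We write $\g(E)$ for the Lie superalgebra and $L(E)$ for its simple affine vertex superalgebra at the level \eqref{families}. The coprimality condition implies $\kappa\neq0$.

Let $R_s(E)$ denote $\gl(E)$ in the family (A). In the other families, let it denote the space of skew-adjoint operators for odd $s$, and of self-adjoint operators for even $s$. In all cases, $x^s\in R_s(E)$ for even $x\in\g(E)$.

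\subsection{Associated varieties}

\begin{lemma}\label{lower}
If $x\in\g(E)$ is even and $x^q=0$, then $x\in X_{L(E)}$.
\end{lemma}

\begin{proof}
Let $\sh$ be attached to $x$ as in Sect.~\ref{sec:W}. Choose a Borel subalgebra of $\g=\g(E)$ for which $\sh$ is dominant. Suppose that $x$ does not vanish on the maximal ideal $N\subset V^k(\g)$, and let $j>0$ be minimal with $x(N_j)\neq0$. Then $x$ defines a nonzero functional on the lowest weight space of $N/U(\widehat\g)N_{<j}$. As $x\in\g_{-1}$, this functional is supported on the $\sh$-eigenvalue $j$. Hence $V^k(\g)$ has a simple subquotient of highest weight $k\Lambda_0+\nu-j\delta$, with $\nu(\sh)\geq j$.

We use the Kac--Kazhdan linkage principle \cite{KK}; for superalgebras, see \cite{GK} and \cite[Sect.~1]{GS}. Since $\kappa\neq0$, it expresses $j\delta-\nu$ as a sum of positive real roots $\beta=\alpha+i\delta$. Each of them satisfies
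$$(\xi+\rho,\alpha)+i\kappa\in\half(\alpha,\alpha)\Z$$
for some $\xi$ in the root lattice of $\g$. If $(\alpha,\alpha)\neq\pm1$, this forces $i\kappa\in\Z$, so $q$ divides $i$; in this case $|\alpha(\sh)|\leq q-1$. If $(\alpha,\alpha)=\pm1$, it forces $q$ to divide $2i$; in this case $|\alpha(\sh)|\leq(q-1)/2$. So $i+\alpha(\sh)$ is positive for $i>0$, and it is nonnegative for $i=0$. Summing gives $j-\nu(\sh)>0$, a contradiction.
\end{proof}

We need the converse only for large superdimension.

\begin{lemma}\label{upper}
Assume that $|t|$ is sufficiently large in terms of $q$, and that $t$ is positive or even. Then every nilpotent $x\in X_{L(E)}$ satisfies $x^q=0$.
\end{lemma}

\begin{proof}
There is a purely even or purely odd space $E_0$ of superdimension $t$ in the same family. The level $k$ is admissible for the Lie algebra $\g(E_0)$. By \cite{KW88}, the maximal ideal of $V^k(\g(E_0))$ is generated by one singular vector. Its weight is $k\Lambda_0+\theta-q\delta$ in the families (A) and (O1), and $k\Lambda_0+2\theta_s-q\delta$ in (O2). Here $\theta$ is the highest root and $\theta_s$ is the highest short root. So the singular vector has conformal weight $q$, and it generates a copy of the traceless part $R$ of $R_q(E_0)$.

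The module $R$, the weight spaces of the affine vertex algebra and the action of the currents are all defined in Deligne's category $\operatorname{Rep}(GL_t)$ or $\operatorname{Rep}(O_t)$ \cite{Del}. For large $|t|$, evaluation on $E_0$ is fully faithful on tensors of bounded rank, by the fundamental theorems of invariant theory. Hence the embedding of $R$ in weight $q$ comes from a morphism in Deligne's category which is killed by the positive modes. Evaluating on $E$, we get singular vectors of weight $q$ in $V^k(\g(E))$.

Their images in $S^q(\g(E))$ are the coefficients of a covariant $c\,x^q+\sum_{i<q}c_i(x)x^i$. Here the $c_i$ are polynomials without constant term in the $\str(x^j)$, and the expression is the same for $E$ and $E_0$. If $c$ were zero, then $X_{L(E_0)}$ would contain the whole nilpotent cone. By \cite{Ara}, this is false in large rank. So $c\neq0$, and the lemma follows.
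\end{proof}

\subsection{Two collapsing levels}
We consider two ways of enlarging $E$. In both, $f$ is a single Jordan block on the factor $\C^q$ or $\C^\ell$, which carries its $\sll_2$-invariant form.

\begin{enumerate}[label=(\roman*)]
\item $\widetilde E=E\oplus(\C^q\otimes E')$. Here $E'$ is one-dimensional or, in the orthosymplectic case, possibly a plane with an alternating form. In that case, its parity is the one that makes $\C^q\otimes E'$ supersymmetric. We put $t'=\sdim E'$.
\item $\widetilde E=\C^\ell\otimes E$, with $\ell=q-1$ and $t\neq0$. In the family (O1), the form on this space is skew-supersymmetric, and $\g(\widetilde E)$ means the algebra attached to its parity shift.
\end{enumerate}
The space $\widetilde E$ again satisfies the coprimality condition. Let $\widetilde k$ be its level, and let $\widetilde\kappa$ be the shifted level. In case (ii) of (O1), it is convenient to use the form $\half\str_{\C^\ell\otimes E}$, for which $\widetilde\kappa=(\ell t+2)/q$.

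\begin{proposition}\label{collapse}
In both cases, $\W_{\widetilde k}(\g(\widetilde E),f)$ is generated by the currents of $\fa=\g(E)$, and it is isomorphic to $L(E)$.
\end{proposition}

For $\sll_N$, and in several cases for $\so_N$ and $\symp_N$, this is known \cite{AvEM,AMP}. The proof follows the method of \cite{AMP}.

\begin{proof}
In case (i), the generators in (W1) are $\fa$ in weight one, $R_s(E')$ in weight $s$ for $1\leq s\leq q$, and the off-diagonal blocks in weight $(q+1)/2$. The latter form $E\otimes E'$, together with its dual in the family (A). Note that $\fa'=R_1(E')$ is $\gl_1$, $0$ or $\symp_2$, and that $R_2(E')$ is one-dimensional. In case (ii), the generators are $\fa$ in weight one and $R_s(E)$ in weight $s$ for $2\leq s\leq\ell$. Case (ii) is trivial for $q=2$, so there we assume $q>2$.

\emph{Step 1: levels.} On $\fa$, the form $\half\str_M$ is a multiple of $(\cdot,\cdot)$. In the family (A), the multiple is $t$ for $M=\gl(E)$ and $1$ for $M=E\oplus E^*$. In the other families, it is $1$, $t-2$ and $t+2$ for $M=E$, $\Lambda^2E$ and $S^2E$. We apply \eqref{level}.

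In case (i), $\widetilde\kappa=\kappa+t'$, so $\fa$ has level $\widetilde\kappa-h^\vee-t'=k$. The level of $\fa'$ is zero. Indeed, let $J\in\gl_1$ act on the off-diagonal blocks by $\pm1$. Both terms of \eqref{level} then equal $tt'$. For $\symp_2$, the level in units of $\half\str_{E'}$ is $q\widetilde\kappa-t-(qt'-2)=0$ in (O1), and $q\widetilde\kappa-t-qt'=0$ in (O2).

In case (ii), the level of $\fa$ is $\ell\widetilde\kappa-\ell t$ in (A) and (O1), and $\ell\widetilde\kappa-\ell t+2$ in (O2). Each of these equals $k$.

\emph{Step 2: central charges.} In the families (A) and (O1), formula \eqref{cc} becomes
\begin{equation}\label{odd function}
c=\sum_rm_r\,\gamma(r-q),\qquad\gamma(v)=\frac{v(q^2+1-v^2)}{2q}.
\end{equation}
The function $\gamma$ is odd. So the off-diagonal blocks contribute zero, and the other generators of weights $s$ and $q+1-s$ cancel. Only the contribution of $\fa$ remains, and it is the central charge of $L(E)$.

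In the family (O2), put $T=\sdim\widetilde E$. In cases (i) and (ii) respectively, \eqref{cc} reads
\begin{align*}
2c&=t(t-1)+tt'(3q^2-1)+t'^2(2q^3-q)-3t'q^2-q(T-1)(T-2)-Tt'(q^2-1),\\
2c&=t^2(2\ell^3-\ell)-t(3\ell^2-2)-q(T-1)(T-2)-Tt\ell(\ell-1).
\end{align*}
Substituting $T=t+qt'$ and $T=\ell t$, both give $2c=(t-1)(t-q(t-2))$. Again, $c$ is the central charge of $L(E)$.

\emph{Step 3: the conformal vector.} Let $V$ be the simple $\W$-superalgebra, and let $V'$ be the subalgebra generated by $\fa$. The currents of $\fa'$ are orthogonal to all vectors of weight one, so they vanish in $V$. Let $\bar\omega$ be the difference between the conformal vector and the Sugawara vector of $\fa$. It commutes with $V'$, and it has central charge zero by Step~2. So it is orthogonal to $V'_2+\C\bar\omega$.

In case (i), the remaining generators of weight two are off-diagonal. They change sign under the automorphism induced by $-1_E$, which fixes $\bar\omega$. In case (ii), $V_2/(V'_2+\C\bar\omega)$ is a quotient of the traceless part of $R_2(E)$. The Casimir element acts on it by $2t\neq0$, so it has no invariant functional. In both cases, $\bar\omega$ is orthogonal to $V_2$. Hence $\bar\omega=0$.

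\emph{Step 4: the other generators.} Suppose that $V\neq V'$, and let $s$ be the lowest weight of $V/V'$. This weight space is a quotient of the space of generators of weight $s$, and the positive modes of $\fa$ kill it. By Step~3, the Casimir element of $\fa$ acts on it by $2\kappa s\neq0$.

In case (ii), the Casimir eigenvalues on $R_s(E)$ are even integers. So $q$ divides $s$, which is impossible for $2\leq s\leq q-1$. In case (i), $\fa$ acts trivially on $R_s(E')$, so only the off-diagonal generators remain. If $\fa'\neq0$, they lie in the image of the zero modes of $\fa'$, which act by zero on $V$. If $\fa'=0$, the Casimir eigenvalue is $t-1$, whereas $2\kappa s=\kappa(q+1)$ is not an integer. Hence $V=V'$. It is a simple quotient of $V^k(\fa)$, that is, $L(E)$.
\end{proof}

\section{Level--rank duality}\label{sec:duality}

\subsection{The duality}

\begin{theorem}\label{duality}
Assume that all parts of $\lambda$ and $\mu$ are at most $q$.
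\begin{enumerate}[font=\normalfont]
\item Up to conformal isomorphism, $\W_q(\lambda|\mu)$ depends only on the parts smaller than $q$.
\item $\W_q(\lambda|\mu)$ is conformally isomorphic to $\W_q(q-\lambda\,|\,q-\mu)$ in the families {\rm (A)} and {\rm (O2)}, and to $\W_q(q-\mu\,|\,q-\lambda)$ in the family {\rm (O1)}.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $x\in\fa=\g(E)$ have Jordan type $(\lambda|\mu)$. By Lemma~\ref{lower}, $x\in X_{L(E)}$. In either case of Proposition~\ref{collapse}, we obtain an embedding $\iota\colon X_{L(E)}\to S_f$ with $\iota(0)=f$. It is equivariant for the connected group $A$ with Lie algebra $\fa_{\bar0}$. Put $y=\iota(x)$. The closure of $A.x$ contains $0$, so the closure of $A.y$ contains $f$. Hence $y$ is nilpotent, and Theorem~\ref{propagation} gives
\begin{equation}\label{transfer}
\W_k(\g(E),x)\simeq\W_{\widetilde k}(\g(\widetilde E),y).
\end{equation}
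It remains to find the Jordan type of $y$.

(1) We use case (i). The automorphism induced by $-1_E$ fixes $\fa$, so it acts trivially on the simple $\W$-superalgebra. Thus the image of $\iota$ consists of block diagonal elements. Since the currents of $\fa$ are linear coordinates on $S_f$, we have $\iota(x)=f+x+\zeta(x)$, where $\zeta(x)$ commutes with $\fa$. The map $\zeta$ is $A$-invariant and vanishes at $0$. So it vanishes at $x$, and $y=f+x$. Therefore \eqref{transfer} adds the summand $\C^q\otimes E'$ to $(E,x)$. The blocks of size $q$ of any nilpotent element form a direct sum of such summands, which can be taken orthogonal in the orthosymplectic case. This proves (1).

(2) By (1), we may add parts equal to $q$ to $\lambda$, and thus assume that $t$ is large and positive. We use case (ii). The superdimension of $\widetilde E$ is $\ell t$. In the family (O1) it becomes $-\ell t$ after the parity shift, which is even. So Lemma~\ref{upper} applies to $\widetilde E$. Since $f^q=0$, Lemmas~\ref{lower} and \ref{inclusion} give $y\in X_{L(\widetilde E)}$. Hence
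$$y^q=0.$$

Write $y=f\otimes1+\sum_{s=1}^\ell e^{s-1}\otimes A_s$. Evaluating the currents of $\fa$ gives $\ell A_1=x$. Let $v\in\C^\ell$ be a highest weight vector. For $a\in E$, we have
$$y^i(v\otimes a)\equiv f^iv\otimes a+i\,f^{i-1}v\otimes A_1a\quad\text{modulo }\sum_{j\leq i-2}f^jv\otimes E.$$
Make $\widetilde E$ a $\C[z]$-module by letting $z$ act as $y$. The congruence shows that $v\otimes E$ generates this module, and that
$$\widetilde E\simeq E[z]/P(z)E[z],\qquad P(z)=z^\ell-xz^{\ell-1}+\cdots.$$
Since $y^q=0$, the monic matrix polynomial $P$ divides $z^q$. Comparing the first two coefficients gives $P(z)(z+x)=z^q$. Multiplication by $P$ therefore yields a parity-preserving exact sequence of $\C[z]/(z^q)$-modules
$$0\to E[z]/(z+x)E[z]\to E[z]/z^qE[z]\to\widetilde E\to0.$$
The first term is $E$, with $z$ acting as $-x$. The middle term is free, hence injective. So it is the direct sum of an injective hull of the first term and a free module. The injective hull of a block of size $i$ is a block of size $q$, and the quotient is a block of size $q-i$.

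Thus $y$ has Jordan types $q-\lambda$ and $q-\mu$ on $\C^\ell\otimes E_{\bar0}$ and $\C^\ell\otimes E_{\bar1}$, up to parts equal to $q$. These parts can be removed by (1). In the family (O1), the parity shift exchanges the two partitions. Now \eqref{transfer} gives (2).
\end{proof}

\subsection{Rational case}
For a Lie algebra at an admissible level, $\W_k(\g,f)$ is called exceptional when $f$ lies in the dense orbit of $X_{L_k(\g)}$. In type $A$, the next result lifts equalities of characters and modular data in \cite{ABvEY} to isomorphisms.

\begin{corollary}\label{rational}
Let $\g$ be $\sll_N$, $\so_N$ or $\symp_N$, at a boundary admissible level with denominator $q\geq2$. Write $N=aq+s$ with $0\leq s<q$. The exceptional $\W$-algebra of $\g$ is isomorphic to the simple principal $\W$-algebra of $\g'$, at the boundary level with the same denominator, where
$$\g'=\begin{cases}\sll_s&(\g=\sll_N),\\ \so_s&(\g=\so_N),\\ \symp_s&(\g=\symp_N,\ s\text{ even}),\\ \so_{q-s}&(\g=\symp_N,\ s\text{ odd}).\end{cases}$$
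\end{corollary}

\begin{proof}
By \cite{Ara}, the Jordan type of $f$ is the largest one for $\g$ with parts at most $q$. It is $(q^a,s)$, with two exceptions. It is $(q^a,s-1,1)$ for $\so_N$ with $s>0$ even, and $(q^{a-1},q-1,s+1)$ for $\symp_N$ with $s$ odd. Except in the last case, removing the parts equal to $q$ leaves a principal Jordan type. In the last case, Theorem~\ref{duality} (2) replaces $(q-1,s+1)$ by $(q-s-1,1)$, which is principal in $\so_{q-s}$.
\end{proof}

\begin{example}
Take $\lambda$ and $\mu$ with one part each, both smaller than $q$. Theorem~\ref{duality} then gives isomorphisms between the simple principal $\W$-superalgebras, at the levels \eqref{families}, of the following pairs:
\begin{align*}
\sll_{m|n}&\leftrightarrow\sll_{q-m|q-n},\\
\osp_{2m+1|2n}&\leftrightarrow\osp_{q-2n|q-2m-1}\quad(q\text{ odd}),\\
\osp_{2m+1|2n}&\leftrightarrow\osp_{q-2m-1|q-2n}\quad(q\text{ even}).
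\end{align*}
For $(m,n)=(2,1)$, the first line realizes the $\mathcal N=2$ minimal models as simple principal $\W$-superalgebras of $\sll_{q-2|q-1}$.
\end{example}

\begin{example}
Let $q>2n$ be coprime to $2n$. The algebra $\W_q(1,1\,|\,2n)$ in the family (O1) is the simple principal $\W$-superalgebra of $\osp_{2|2n}$ which is Feigin--Semikhatov dual to $\W_k(\so_{2n+1},f_{\mathrm{sub}})$ at $k+h^\vee=q/2n$. Theorem~\ref{duality} gives
$$\W_q(1,1\,|\,2n)\simeq\W_q(q-2n\,|\,q-1,q-1),$$
where the right-hand side is a $\W$-superalgebra of $\osp_{q-2n|2q-2}$. The rationality, the classification of simple modules and the character formulae of \cite{FN} therefore hold for it as well. The same is true for all algebras obtained from either side by adding parts equal to $q$.
\end{example}

\end{document}
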